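\documentclass[a4paper,11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\prob}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\G}{\mathcal G}
\newcommand{\N}{\mathcal N}
\newcommand{\Ot}{\tilde O}
\newcommand{\eps}{\varepsilon}
\newcommand{\sd}{\mathbin{\triangle}}
\newcommand{\one}{\mathbf 1}

\begin{document}
\title{On the Value of the Domination Number of the Sparse Random Graph}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the domination number of the random graph $\G(n,d/n)$ up to $o(n)$, for every sufficiently large constant $d$. In much denser random graphs this parameter sits at the first moment threshold, but Glebov, Liebenau and Szab\'o showed that for constant $d$ it misses that threshold by a linear amount. We prove that it lies at the point where the number of clusters of small dominating sets stops being exponential, and that this point is given by the survey propagation formula, also called one-step replica symmetry breaking. The interpolation method, which supplies one of the two bounds in related problems, is not used. Both bounds come from following the clusters as vertices are added to the graph.
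\end{abstract}

\section{Introduction}

Let $\G(n,p)$ be the binomial random graph and let $d=np$. An event holds \emph{asymptotically almost surely (a.a.s.)} if its probability tends to $1$ as $n\to\infty$. A vertex is \emph{dominated} by a set $S$ if it lies in $S$ or has a neighbour there. The \emph{domination number} $D(G)$ is the least size of a set that dominates every vertex of $G$.

For large $p$ the domination number of $\G(n,p)$ is found at the first moment threshold, the size at which the expected number of dominating sets passes $1$. Wieland and Godbole~\cite{WG} proved concentration on two values at this threshold when $p$ is constant or decreases very slowly. Glebov, Liebenau and Szab\'o~\cite{GLS} reached $p\gg n^{-1/2}\ln^2n$, and Bohman, Warnke and Zhu~\cite{BWZ} reached $p\ge n^{-2/3}\ln^3n$.

For constant $d$ the picture is different. It was shown in~\cite{GLS} that $D(\G(n,d/n))$ stays within about $\sqrt n$ of its median, and that the median exceeds the first moment threshold by $\Omega(n)$. This leaves open where the median is. As far as we know, for large fixed $d$ even the convergence of $D(\G(n,d/n))/n$ has not appeared in the literature. Zhao, Habibulla and Zhou~\cite{ZHZ} studied the problem by leaf removal for small $d$ and by the non-rigorous cavity method in general.

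For several other problems more is known. Bayati, Gamarnik and Tetali~\cite{BGT} used interpolation to prove that the independence ratio of $\G(n,d/n)$ converges. The cavity method of M\'ezard and Parisi~\cite{MP} predicts such limits. Ding, Sly and Sun confirmed its predictions for the independence number of random regular graphs of large degree~\cite{DSS1} and for random $k$-SAT with large $k$~\cite{DSS2}. In~\cite{DSS2}, as in the bound of Ayre, Coja-Oghlan and Greenhill~\cite{ACG} for colouring, non-existence of solutions is proved by interpolation. That method needs a convexity property of the constraints. We know of no such property for domination, where every vertex is both a variable and a constraint.

In this paper we determine the limit of $D(\G(n,d/n))/n$ for all large $d$. The formula is the one that the recipe of~\cite{MP} produces, and we describe it first.

Vertices will have \emph{types} $0,1,2$. Roughly, a vertex has type $0$ if it lies in no optimal set, type $2$ if we would save a vertex by not having to dominate it, and type $1$ otherwise. Suppose a new vertex is joined to vertices of types $\tau_1,\dots,\tau_m$, exactly $k$ of which equal $2$. Its type $\tau$ and the change $\Delta$ of the optimum are defined by
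\begin{equation}\label{rule}
(\tau,\Delta)=\begin{cases}(1,\,1-k)&\text{if }k\ge1,\\ (0,\,0)&\text{if $k=0$ and some }\tau_i=1,\\ (2,\,1)&\text{if all }\tau_i=0.\end{cases}
\end{equation}
For a new edge put $\Delta_e(\tau_1,\tau_2)=-1$ if $\tau_1+\tau_2\ge3$, and $\Delta_e=0$ otherwise.

A \emph{field} is a probability vector $\xi$ on $\{0,1,2\}$. Given $y>0$ and fields $\xi_1,\xi_2,\dots$, draw types $\tau_i\sim\xi_i$ independently and put
\[
z_j=\E\big[e^{-y\Delta}\one\{\tau=j\}\big],\qquad z=z_0+z_1+z_2,\qquad T=\frac{(z_0,z_1,z_2)}z,\qquad z_e=\E\, e^{-y\Delta_e(\tau_1,\tau_2)}.
\]
Now let the $\xi_i$ be independent with law $\pi$, and let $m$ be Poisson with mean $d$. We call $\pi$ a \emph{fixed point} for $y$ if the field $T$ again has law $\pi$. Put
\[
\Phi(y,\pi)=\E\ln z-\frac d2\,\E\ln z_e,\qquad \gamma(y,\pi)=-\frac{\partial}{\partial y}\Phi(y,\pi).
\]

To single out the right fixed point we use the first moment. With $h(x)=-x\ln x-(1-x)\ln(1-x)$, the expected number of dominating sets of size $xn$ is $e^{ns(x)+o(n)}$, where
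\[
s(x)=h(x)+(1-x)\ln(1-e^{-dx}).
\]
Let $x_0$ be the unique zero of $s$ in $(0,1/2)$, so that $x_0n$ is the first moment threshold up to $o(n)$. Put
\[
B(x)=de^{-dx},\qquad Y(x)=B(x)-\ln x,\qquad y_0=Y\big(x_0+\tfrac12d^{-1.1}\big).
\]
A law $\pi$ is \emph{admissible} if $a=1-\xi(0)$ satisfies $|\E a-x_0|\le d^{-1.05}$ and $\E a^2\le d^{-1.04}$. When there is a unique admissible fixed point $\pi_y$, we write $\Phi(y)=\Phi(y,\pi_y)$, $\gamma(y)=\gamma(y,\pi_y)$ and
\[
\Sigma^*(y)=\Phi(y)+y\gamma(y).
\]

\begin{thm}\label{MAIN}
For every sufficiently large $d$ there is $y_*>y_0$ with the following properties. For each $y\in[y_0,y_*]$ there is exactly one admissible fixed point. The function $\Sigma^*$ is positive on $[y_0,y_*)$ and vanishes at $y_*$. Finally,
\[
\frac{D(\G(n,d/n))}n\longrightarrow\gamma(y_*)=-\frac{\Phi(y_*)}{y_*}\qquad\text{in probability.}
\]
\end{thm}

Thus $y_*$ is the first zero of $\Sigma^*$ after $y_0$, and the limit is determined by the recursion alone. Our second theorem explains what $\Sigma^*$ counts.

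\begin{thm}\label{CLUSTERS}
Let $d$ be sufficiently large. A.a.s.\ any two dominating sets of $\G(n,d/n)$ of size at most $(x_0+2d^{-1.1})n$ either differ in at most $d^{-1.05}n$ vertices or share at most $d^{-1.05}n$ vertices. The first alternative is an equivalence relation, whose classes we call clusters. For $y_0<y<y_*$ and $0<\eta<d^{-1.1}$, a.a.s.\ the number $\N$ of clusters containing a set of size at most $(\gamma(y)+\eta)n$ satisfies
\[
\Sigma^*(y)-o(1)\le\frac1n\ln\N\le\Sigma^*(y)+y\eta+o(1).
\]
\end{thm}

The proof weights each cluster by the size of its smallest set and asks how the weights change when a vertex is added. It has three main steps.

First we show that a typical cluster responds to a new vertex according to \eqref{rule}. This rests on a monotonicity particular to domination: deleting an edge that a set does not need can only make that set more likely to be selected. As a result, a union bound can be run under the true distribution of the graph and the selected set.

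Next, as long as exponentially many clusters share the weight, a contraction argument shows that the types of random vertices are independent and have fields of law $\pi_y$. Finally we exclude an isolated family of clusters lying below the predicted value. This last step takes the place of interpolation.

Several tools are borrowed. Clusters defined by a gap in the overlaps go back to M\'ezard, Mora and Zecchina~\cite{MMZ} and Achlioptas, Coja-Oghlan and Ricci-Tersenghi~\cite{ACR}. Repairing a weak second moment bound by concentration is Frieze's idea~\cite{Fr}. Summing the effects of single vertices is the scheme of Aizenman, Sims and Starr~\cite{ASS}. The invariance equations in Section~\ref{SEC:rec} are modelled on those of Panchenko~\cite{Pa}, and proving independence by contraction follows Talagrand~\cite{Ta2}. We also use the pinning argument of~\cite{Mo,CKPZ}.

\subsection*{Notation and structure of the paper}
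Throughout, $d$ is a large constant, $G\sim\G(n,p)$ with $np\to d$, and
\[
L=\ln d,\qquad w=d^{-1.1},\qquad\delta=d^{-1.05},\qquad x_1=x_0+2w.
\]
Constants in $O(\cdot)$ are absolute, and $\Ot(\cdot)$ also hides a power of $L$. The symbols $o(\cdot)$ and $\Omega(\cdot)$ refer to $n\to\infty$ and may depend on $d$. We ignore rounding.

Sections~\ref{SEC:exp} and~\ref{SEC:var} define the clusters and count them approximately. Section~\ref{SEC:rig} establishes the rule \eqref{rule}. Section~\ref{SEC:rec} analyses the recursion, and Section~\ref{SEC:lim} proves both theorems. Section~\ref{SEC:conc} lists some open problems.

\section{Expectation}\label{SEC:exp}

Expanding $s$ gives $dx_0=L-2\ln L+O(\ln L/L)$. Moreover, for $|x-x_0|\le\delta$ and $c=dx$,
\begin{equation}\label{dict}
\begin{aligned}
d\,s(x)&=c\ln(ed/c)-B(x)+\Ot(1/d), & B(x)&=L^2\big(1+O(\ln L/L)\big),\\
s'(x)&=Y(x)+\Ot(1/d), & Y'(x)&=-dL^2\big(1+O(\ln L/L)\big).
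\end{aligned}
\end{equation}
In particular $s(x_1)\le2.1wL^2$.

\begin{lem}\label{pairs}
Let $x_0\le x\le x_1$ and $c=dx$. The expected number of ordered pairs of dominating sets $S,S'$ of size $xn$ with $|S\setminus S'|=tn/d$ is at most $\exp\big(n[s(x)+\psi(t)+\Ot(d^{-2})]+o(n)\big)$, where
\[
\psi(t)=\begin{cases}0&\text{if }t\le1/d,\\ -\min\{t,1\}L^2/(10d)&\text{if }1/d<t\le c/2,\\ s(x)-(c-t)L/(25d)&\text{if }c/2<t\le c-d^{-0.9}.\end{cases}
\]
\end{lem}

\begin{proof}
Put $q=e^{-c}$ and $B=dq$. At least $(1-2x)n$ vertices lie outside $S\cup S'$. Each is dominated by both sets with probability $1-2q+qe^{-t}+o(1)$, independently of the others. Since $\ln(1-2q+qe^{-t})\le\ln(1-q)-q(1-e^{-t})$, the bound holds with $g(t)/d$ in place of $\psi(t)$, where
\[
g(t)=c\,h(t/c)+t\ln(ed/t)-B(1-e^{-t}).
\]
For $t\le1/d$ we have $g(t)\le\Ot(1/d)$. For $1/d<t\le1$ we have $g(t)\le t(4L-0.6L^2)$. For $1\le t\le c/2$ we have $g(t)\le L+0.51L^2-0.62L^2$.

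Now let $\sigma=c-t\in[d^{-0.9},c/2]$. By \eqref{dict}, $g(c)=d\,s(x)+\Ot(1/d)$, and
\[
g(t)-g(c)\le\sigma\ln\frac{ec}\sigma-\sigma\ln\frac dc+\frac{B^2e^\sigma}d\le-\frac{\sigma L}{20}+\sigma .
\]
Here $B^2e^\sigma/d\le\sigma$ holds at both ends of the interval, and hence throughout by convexity.
\end{proof}

It is convenient to allow undominated vertices at a price. The \emph{cost} of a set is
\[
H(S)=H_G(S)=|S|+\#\{\text{vertices not dominated by }S\}.
\]
Adding an undominated vertex to $S$ does not raise the cost, so $\min H=D(G)$. Adding an edge to $G$ lowers $H(S)$ by $0$ or $1$.

Call $G$ \emph{separated} if all sets $S,S'$ of cost at most $x_1n$ satisfy $|S|\ge(x_0-w)n$ and one of $|S\sd S'|\le\delta n$ and $|S\cap S'|\le\delta n$. This property is preserved when edges are deleted.

\begin{lem}\label{sep}
The graph $G$ is separated with probability $1-e^{-\Omega(n)}$.
\end{lem}

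\begin{proof}
Consider sets of size $(x_1-u)n$ that leave at most $un$ vertices undominated. Their expected number is $\exp(n\beta+o(n))$ with
\[
\beta\le h(x_1)+h(u)+(1-x_1)\ln(1-e^{-d(x_1-u)})\le s(x_1)+h(u)-0.9uL^2,
\]
by concavity of $x\mapsto\ln(1-e^{-dx})$. This is negative for $u\ge3w$, which gives the bound on $|S|$.

So each set of cost at most $x_1n$ extends to a dominating set of size $x_1n$ by adding at most $3wn$ vertices. By Lemma~\ref{pairs}, with probability $1-e^{-\Omega(n)}$ no two dominating sets of that size have $d^{-0.06}\le t\le c-d^{-0.06}$. Finally $2d^{-1.06}+6w\le\delta$.
\end{proof}

In a separated graph, $|S\sd S'|\le\delta n$ is an equivalence relation on the sets of cost at most $x_1n$. Its classes are the \emph{clusters}. Sets in different clusters are at distance more than $n/d$. The cost $H(C)$ of a cluster $C$ is the least cost of a member, and the members attaining it are its \emph{ground states}.

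Every cluster has a ground state that is a dominating set, so these clusters correspond to those of Theorem~\ref{CLUSTERS}. If $S$ is a ground state, then
\begin{equation}\label{locmin}
H(S\sd M)\ge H(S)\qquad\text{whenever }|M|\le n/(10d).
\end{equation}
We write $\N(x)$ for the number of clusters of cost at most $xn$.

\section{The variance}\label{SEC:var}

Let $X_x$ be the number of dominating sets of size $xn$. We use the following estimate of Bohman, Warnke and Zhu~\cite[Theorem~2]{BWZ}. Consider the random bipartite graph with two classes of size $k$ and edge probability $p$. The probability that it has no isolated vertex is at most
\begin{equation}\label{bwz}
\exp\big(-\lambda+\kappa\ln(1+\lambda/\kappa)\big),\qquad\text{where }\lambda=2k(1-p)^k,\quad\kappa=2k^2p(1-p)^{2k-1}.
\end{equation}

\begin{lem}\label{second}
For $x_0+d^{-1.5}\le x\le x_1$ we have $\E X_x^2\le(\E X_x)^2\exp(\Ot(d^{-2.9})n)$.
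\end{lem}

\begin{proof}
As $s(x)\ge d^{-1.5}$, the pairs covered by Lemma~\ref{pairs} contribute at most $e^{2ns(x)+o(n)}$. It remains to consider pairs with $|S\cap S'|=\sigma n/d$ and $\sigma\le d^{-0.9}$. Put $q=(1-p)^{xn}=\Ot(1/d)$. The vertices outside $S\cup S'$ are dominated by both sets with probability at most
\[
(1-2q+q^2e^{\sigma}+o(1))^{(1-2x)n}\le(1-q)^{2(1-2x)n}\exp(\Ot(d^{-2.9})n).
\]

Independently of this, $S$ and $S'$ must dominate each other. Take a random bipartite graph on disjoint copies of $S$ and $S'$. Mutual domination has the same probability as the event that no vertex of $S\setminus S'$ or $S'\setminus S$ is isolated in it. By Harris's inequality, this probability is at most $(1-q)^{-2\sigma n/d}$ times the probability of having no isolated vertex at all. In \eqref{bwz} we have $\lambda=2xqn$ and $\kappa=\Ot(d^{-3})n$. So mutual domination has probability at most $(1-q)^{2xn}\exp(\Ot(d^{-2.9})n)$. Multiplying the two bounds proves the lemma.
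\end{proof}

\begin{lem}\label{count}
With probability $1-e^{-\Omega(n)}$ we have $D(G)\le(x_0+d^{-1.4})n$. For fixed $x\le x_1$, a.a.s.\ $\N(x)\le e^{ns(x)+o(n)}$. If also $x\ge x_0+d^{-1.4}$, then a.a.s.\ $\N(x)\ge e^{n(s(x)-d^{-1.4})}$.
\end{lem}

\begin{proof}
The upper bound on $\N(x)$ follows from $\N(x)\le X_x$. Let $x\ge x_0+d^{-1.4}$, put $\theta=d^{-1.44}$, and let $K=\E X_{x-\theta}$. Let $\mathcal A$ be the event $X_{x-\theta}\ge K/2$. By Lemma~\ref{second} and the Paley--Zygmund inequality, $\prob(\mathcal A)\ge\exp(-\Ot(d^{-2.9})n)$. Let $\mathcal B$ be the event that fewer than $K/4$ sets of size $(x-\theta)n$ leave at most $\theta n$ vertices undominated.

Take $G\in\mathcal A$. For each dominating set of size $(x-\theta)n$, choose one edge from every outside vertex into the set. Let $\alpha_e$ be the proportion of these sets for which $e$ is chosen. Then $\sum\alpha_e^2\le\sum\alpha_e\le n$. For any $G'\in\mathcal B$, at least half of the sets lose more than $\theta n$ chosen edges in $G'$, so $\sum_{e\in G\setminus G'}\alpha_e\ge\theta n/2$. Thus $G$ has convex distance at least $\theta\sqrt n/2$ from $\mathcal B$. Talagrand's inequality~\cite{Ta1} gives $\prob(\mathcal A)\prob(\mathcal B)\le e^{-\theta^2n/16}$, and therefore $\prob(\mathcal B)=e^{-\Omega(n)}$.

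Off $\mathcal B$, each of at least $K/4$ sets extends to a dominating set of size $xn$. Each such set arises at most $e^{h(\theta)n}$ times, so $X_x\ge\exp(n[s(x)-\Ot(\theta)])$. In particular $D(G)\le xn$. By Lemma~\ref{pairs}, a.a.s.\ at most $\exp(n[s(x)+\Ot(d^{-2})])$ ordered pairs of these sets lie in a common cluster. The Cauchy--Schwarz inequality now gives the lower bound on $\N(x)$.
\end{proof}

Call $G$ \emph{good} if it is separated and $D(G)\le(x_0+w)n$. This fails with probability $e^{-\Omega(n)}$.

We shall compare good graphs that differ in a few vertices and edges, so that all costs change by $o(n)$. Each cluster of cost at most $(x_0+3w/2)n$ in one graph then corresponds to a unique cluster of the other, namely the one with nearby members. We regard the two as the same cluster.

For $n$ in the window $W_N=[N,N+N^{1/4}]$, the laws $\G(n,d/N)$, $\G(n,d/n)$ and $\G(n,d/(n+1))$ are within $o(1)$ of each other in total variation. Indeed, their expected numbers of edges differ by $o(\sqrt n)$.

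A \emph{profile} is a nondecreasing right-continuous function $\Sigma:[0,x_1)\to\{-\infty\}\cup[0,1/d]$ for which there is a sequence of integers $N\to\infty$ with the following property. At every continuity point $x$ of $\Sigma$, we have $n^{-1}\ln\N(x)\to\Sigma(x)$ in probability in $\G(n,d/n)$, uniformly for $n\in W_N$. Put $x_\Sigma=\min\{x:\Sigma(x)\ge0\}$. Then $D(G)/n\to x_\Sigma$ along this sequence.

\begin{lem}\label{profile}
Every sequence $N\to\infty$ has a subsequence that defines a profile. Every profile satisfies $x_0\le x_\Sigma\le x_0+d^{-1.4}$ and $\Sigma\le s$. Also $\Sigma(x)\ge s(x)-d^{-1.4}$ for $x\ge x_0+d^{-1.4}$.
\end{lem}

\begin{proof}
For $0\le\sigma\le1/d$, let $H_\sigma$ be the least number for which there are $\lceil e^{\sigma n}\rceil$ sets of cost at most $H_\sigma$ with pairwise distances above $n/d$. In a separated graph, and for $x\le x_1$, we have $\N(x)\ge e^{\sigma n}$ exactly when $H_\sigma\le xn$. One edge changes $H_\sigma$ by at most $1$, so its variance is at most $dn$ by the Efron--Stein inequality.

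Pass to a subsequence along which $\E H_\sigma/n$ converges for all rational $\sigma$, and let $\Sigma$ be the right-continuous inverse of the limit. This gives the convergence for $n=N$. Adding up to $N^{1/4}$ vertices a.a.s.\ changes all costs by $o(N)$, which gives it on $W_N$. The bounds follow from Lemma~\ref{count}.
\end{proof}

\section{Rigidity}\label{SEC:rig}

A \emph{penalty} is a continuously differentiable Lipschitz function $f$ with $f'>0$ and $f(x_0+3w/2)\ge f(x_0+w)+1$. For a separated graph with at least one cluster, put
\[
Z=\sum_Ce^{-nf(H(C)/n)},\qquad\mu(C)=Z^{-1}e^{-nf(H(C)/n)}.
\]
In a good graph the clusters of cost above $(x_0+3w/2)n$ have total mass at most $(2/e)^n$, so the cutoff at $x_1n$ has no influence.

In this section we fix $f$ and draw $G$. If $\mu$ is defined, we then draw $C\sim\mu$, and a set $S$ uniformly among the dominating ground states of $C$. All events below include the requirement that $\mu$ is defined.

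\begin{lem}\label{mono}
Let $\mathcal E$ be a set of vertex pairs. Condition on $S$ and on the edges outside $\mathcal E$, and suppose that $S$ is a dominating set already with those edges. Then $G\cap\mathcal E$ is stochastically dominated by a $p$-random subset of $\mathcal E$.
\end{lem}

\begin{proof}
Let $\omega(G)$ be the probability that $S$ is selected, given $G$. By Harris's inequality it suffices to show that $\omega(G')\ge\omega(G)$ whenever $G'\subseteq G$ and $S$ dominates $G'$. We may assume $\omega(G)>0$.

Then $G'$ is separated, $H_{G'}\ge H_G$, and $H_{G'}(S)=H_G(S)$. So $S$ is a ground state in $G'$, and its cluster has no more dominating ground states there than in $G$. Distinct clusters of $G'$ lie in distinct clusters of $G$, of no greater cost. As $f$ is increasing, $Z(G')\le Z(G)$. The claim follows.
\end{proof}

Split a vertex set $M$ into \emph{components} by linking vertices at distance at most $2$ in $G$. A closed neighbourhood meets at most one component. Hence $H(S\sd M)-H(S)$ is the sum of the corresponding differences for the components. If $|M|\le n/(10d)$, each of these is nonnegative by \eqref{locmin}.

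Such a set $M$ is a \emph{$K$-move} if $H(S\sd M)\le H(S)+K$. Given some vertices called \emph{roots}, $M$ is \emph{attached} if each of its components is within distance $2$ of a root.

\begin{lem}\label{moves}
Fix $j$ roots and $K\ge0$. For large $n$ and all $k\ge\max\{1,3K\}$, the probability that there is an attached $K$-move with $k$ vertices is at most $12^je^{-L^2k/20}$.
\end{lem}

\begin{proof}
Let $M$ be such a move, and put $R=M\cap S$ and $r=|R|$. Since $S$ is dominating, $H(S\sd M)-H(S)$ equals $k-2r$ plus the number of vertices left undominated. So $r\ge(k-K)/2\ge k/3\ge K$, and at most $r+K\le2r$ vertices are left undominated.

There is a forest $F\subseteq G$ that contains $M$, has one root in each of its $j$ trees, and has at most $2k$ further vertices. It has at most $4^{j+2k}$ possible shapes, and $R\subseteq M$ can be marked in it in at most $3^{j+2k}$ ways. Thus
\[
\sum_{(F,M,R)}\prob(F\subseteq G)\le12^j(24d)^{2k}.
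\]
Fix such a triple. Let $X$ be the set of vertices outside $F$ that have exactly one neighbour in $M$, this neighbour being in $R$. If $F\subseteq G$ and $M$ is a $K$-move with $M\cap S=R$, then one of three things happens.

\smallskip\noindent\emph{(i) $|X|<0.7dr$.} Given $F\subseteq G$, the variable $|X|$ is binomial with mean at least $0.85dr$, because $k\le n/(10d)$. So this case has probability at most $\prob(F\subseteq G)e^{-dr/100}$.

\smallskip\noindent\emph{(ii) At least $0.2dr$ edges join $R$ to $S\setminus V(F)$.} The set $S$ does not need these edges. By Lemma~\ref{mono} their number is dominated by a binomial variable of mean at most $2Lr$. So this case has probability at most $\prob(F\subseteq G)e^{-dr/10}$.

\smallskip\noindent\emph{(iii) $|X\setminus S|\ge dr/2$, and at most $2r$ vertices of $X\setminus S$ have no neighbour in $S\setminus M$.} Indeed, $S\sd M$ leaves every such vertex undominated. Condition on $S$ and on all pairs except those between $X\setminus S$ and $S\setminus M$. This determines $X$, and $S$ does not need the remaining pairs. A vertex has no $p$-random edge to $S\setminus M$ with probability at least $(1-p)^{x_1n}\ge0.9L^2/d$. By Lemma~\ref{mono} and Chernoff's bound, this case has probability at most $\prob(F\subseteq G)e^{-L^2r/5}$.

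\smallskip
In total we obtain at most $3\cdot12^j(24d)^{2k}e^{-L^2k/15}$, which suffices.
\end{proof}

The \emph{type} of a vertex in $C$ is $0$ if it lies in no ground state, $2$ if some ground state leaves it undominated, and $1$ otherwise. A vertex is \emph{loose} if it lies in some but not all ground states.

Adding an undominated vertex to a ground state gives a ground state, so vertices of type $2$ are loose. Every vertex of nonzero type is loose or lies in $S$, and every vertex of $S$ has nonzero type.

\begin{lem}\label{loose}
A.a.s.\ at most $e^{-L^2/25}n$ vertices are loose.
\end{lem}

\begin{proof}
Fix $j$ roots and suppose that all are loose. Each then lies in a $0$-move with a single component. By Lemma~\ref{moves}, these moves have at most $r$ vertices each, except with a probability that tends to $0$ as $r\to\infty$. For fixed $r$ the roots are a.a.s.\ at pairwise distance above $4r+2$. In that case the union of the moves is an attached $0$-move with at least $j$ vertices.

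So all the roots are loose with probability at most $e^{-L^2j/21}+o(1)$. By symmetry, the same bound holds for the $j$th moment of the proportion of loose vertices. Apply Markov's inequality and let $j\to\infty$.
\end{proof}

\begin{lem}\label{cavity}
Fix vertices $u_1,\dots,u_j$, and let $\tau_1,\dots,\tau_j$ be their types in $C$. The following statements hold a.a.s.
\begin{itemize}
\item[(a)] Suppose a new vertex is joined to $u_1,\dots,u_m$. Then its type and the change in $H(C)$ are given by \eqref{rule}, and $u_{m+1},\dots,u_j$ keep their types.
\item[(b)] Suppose disjoint edges are added among $u_1,\dots,u_j$. Then $H(C)$ changes by the sum of their values $\Delta_e$.
\end{itemize}
\end{lem}

\begin{proof}
Take the $u_i$ as roots. The \emph{status} of a root under a set $S'$ is one of: in $S'$, dominated from outside, undominated. Both modifications change the cost of $S'$ by at most $j+1$, and the change depends only on the statuses and on whether the new vertex is used. So only sets $S'\in C$ with $H(S')\le H(S)+K$ matter, where $K=2j+2$.

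Discard the components of $S\sd S'$ that meet no closed neighbourhood of a root. This keeps all statuses and does not raise the cost. What remains is an attached $K$-move. As in the last proof, we may assume that all such moves have at most $r$ vertices and that the roots are at pairwise distance above $4r+10$. Moves at different roots can then be chosen independently, and their costs add.

Hence the least extra cost of prescribing all the statuses is the sum of the least extra costs of prescribing each one, whenever either is at most $K$. Putting $u_i$ into the set costs $1$ if $\tau_i=0$, and $0$ otherwise. Leaving $u_i$ undominated costs $0$ if $\tau_i=2$, and at least $1$ otherwise.

In (a), let $k$ of the neighbours have type $2$. The best extra cost with the new vertex in the set is $1-k$. The best extra cost without it is $0$ if some neighbour has nonzero type, and $1$ otherwise. Leaving it undominated costs at least $1$, with equality if all neighbours have type $0$. This is \eqref{rule}. The statuses available to the other roots at no cost are unchanged.

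In (b), an edge saves $1$ exactly when one end is in the set and the other is undominated. This gives $\Delta_e$.
\end{proof}

For a vertex or edge $o$ of $G$, let $\partial_o$ be the cost of $C$ in $G$ minus its cost in $G-o$. The latter means the least value of $H_{G-o}$ within distance $2\delta n$ of $S$.

\begin{lem}\label{energy}
$\E H(C)=\E\big[\sum_v\partial_v-\sum_e\partial_e\big]+o(n)$.
\end{lem}

\begin{proof}
Fix $r$, and let $uv$ be an edge. Let $\kappa_{uv}=1$ if $u\notin S$ and $v$ is the only neighbour of $u$ in $S$, and let $\kappa_{uv}=0$ otherwise. Let $\iota_{uv}\in\{0,1\}$ be the largest decrease of $H_{G-uv}(S)$ obtainable by changing $S$ on at most $r$ vertices within distance $2r+2$ of $u$ in $G-uv$.

Suppose that the ball of radius $4r+10$ around $v$ is a tree, and that every $(\deg v+1)$-move attached to $v$ has at most $r$ vertices. Consider an optimal change of $S$ in $G-v$ or in $G-uv$. Its components at distance above $2$ from $v$ can be discarded. The rest is such a move, and it splits over the branches of the tree. Therefore
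\[
\partial_v=\one\{v\in S\}+\sum_{u\sim v}(\iota_{uv}-\kappa_{uv}),\qquad\partial_{uv}=(\iota_{uv}-\kappa_{uv})+(\iota_{vu}-\kappa_{vu}).
\]
If this held everywhere, then $\sum\partial_v-\sum\partial_e$ would equal $|S|=H(C)$. By Lemma~\ref{moves}, the expected proportion of vertices where the assumption fails tends to $0$ as $n\to\infty$ and then $r\to\infty$. Each of them causes an error of $O(\deg v+1)$, and the degrees are uniformly integrable.
\end{proof}

\section{The recursion}\label{SEC:rec}

In this section $3L\le y\le3L^2$. We give a field the coordinates $a=\xi(1)+\xi(2)\in[0,1]$ and $b=e^y\xi(2)\in[0,e^y]$. For fields $\xi_1,\dots,\xi_m$ put
\[
A=\prod(1-a_i),\qquad P=\prod(1-e^{-y}b_i),\qquad Q=\prod\big(1+(1-e^{-y})b_i\big).
\]
Then $z_0=P-A$, $z_1=e^{-y}(Q-P)$ and $z_2=e^{-y}A$. The field $T$ has coordinates $\big((z_1+z_2)/z,\;A/z\big)$. From \eqref{rule},
\begin{equation}\label{zb}
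\max\{e^{-y},1-A\}\le z\le1+z_1+z_2,\qquad e^{-y}(Q-1)\le z_1+z_2\le e^{-y}Q.
\end{equation}

We call a quantity \emph{negligible} if it is at most $\exp(-d^c)$ for an absolute constant $c>0$. It remains so after taking a square root or multiplying by $e^{O(L^2)}$.

Let the $\xi_i$ be independent with an admissible law, and let $m$ be Poisson with mean $d$. Then $\E\prod g(\xi_i)=\exp(d\,\E[g-1])$ for bounded $g$. Since $(1-a)^k\le1-ka+k^2a^2$, we obtain for $k\ge1$
\begin{equation}\label{Amom}
\E A=B(\E a)/d,\qquad\E A^k\le(\E A)^ke^{k^2d^{-0.04}},\qquad\prob(A>d^{-0.95})\le e^{-2d^{0.02}}.
\end{equation}
The last bound is Markov's inequality with $k=d^{0.02}$. Suppose in addition that $d\,\E b\le2L^2$ and $\prob(b>d^{-0.9})\le2e^{-d^{0.02}}$. Using $(1+b)^k\le1+kb+k^2b^2$ for $b\le d^{-0.9}$, and $b\le e^y$ otherwise, we get
\begin{equation}\label{Qmom}
\ln\E Q^k=k\big(d\,\E b+O(d^{-0.8})\big)\qquad\text{for }1\le k\le d^{0.01}.
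\end{equation}

A \emph{column} is an infinite sequence of fields, and its positions are called \emph{rows}. Let $\Lambda$ be a random probability measure on columns whose law is invariant under permutations of the rows. Given $\Lambda$, draw $m$ independent columns from it. A superscript $\ell$ means that a quantity is computed in row $\ell$. We write $\langle\cdot\rangle$ for the limiting average over the rows, which exists by exchangeability, and we put $\zeta=\langle z\rangle$.

We call $\Lambda$ a \emph{system} if almost surely each row has an admissible law, and if for $k=1,2$ the marginal $\nu$ of $\Lambda$ on the first $k$ rows satisfies
\begin{equation}\label{inv}
\int g\,d\nu=\E\Big[\frac{z^1\cdots z^k}{\zeta^k}\,g(T^1,\dots,T^k)\,\Big|\,\nu\Big]\qquad\text{for all bounded measurable }g.
\end{equation}
An admissible fixed point gives a system in which all rows are equal.

\begin{lem}\label{apriori}
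Every system has the following properties.
\begin{itemize}
\item[(a)] With positive probability, the mean $\bar a$ of $a$ in the first row satisfies $y=Y(\bar a)+O(d^{-0.15})$. In particular $y=Y(x_0)+\Ot(d^{-0.05})$.
\item[(b)] Almost surely, every row has $\prob(b>d^{-0.9})\le e^{-d^{0.02}}$ and $d\,\E b=B(x_0)+\Ot(d^{-0.05})$.
\item[(c)] Given $\Lambda$, we have $|\zeta-1|\le d^{-0.95}$ except with negligible probability.
\end{itemize}
\end{lem}

\begin{proof}
By Jensen's inequality, the tail bound in \eqref{Amom} also holds for $\langle A\rangle$, given $\Lambda$. So $\zeta\ge1-d^{-0.95}$ except with negligible probability, and always $\zeta\ge e^{-y}$. Condition on the law of the first row. By \eqref{inv},
\[
d\,\E b=d\,\E[A/\zeta]\le B(\bar a)+O(d^{-0.9}).
\]
If $A/z>d^{-0.9}$, then $z<d^{0.9}$, and also $A>d^{-0.95}$ because $z\ge1-A$. Hence \eqref{inv} gives
\[
\prob(b>d^{-0.9})\le d^{0.9}e^y\,\prob(A>d^{-0.95})\le e^{-d^{0.02}}.
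\]
So \eqref{Qmom} applies to every row. Now $\bar a=\E[(z_1+z_2)/\zeta]\le e^{-y}\E[Q/\zeta]$ yields $y\le Y(\bar a)+O(d^{-0.8})$.

For the other direction, remove the conditioning. Then $\E[\langle z_1+z_2\rangle/\zeta]=\E\bar a\le2L/d$, and $\zeta\le1+\langle z_1+z_2\rangle$. So the event $\zeta>1+d^{-1/2}$ has probability at most $4Ld^{-1/2}$. With positive probability, the same bound holds conditionally on the law of the first row. Fix such a law.

By \eqref{Amom} and \eqref{Qmom}, $\|A\|_2\le2\E A$ and $\|Q\|_2\le2\E Q$. By Cauchy--Schwarz, discarding the event above changes $\E A$ and $\E Q$ by a factor $1-O(d^{-0.2})$. Thus $d\,\E b\ge B(\bar a)-\Ot(d^{-0.2})$, and then by \eqref{zb} and \eqref{Qmom}
\[
\bar a\ge e^{-y+B(\bar a)}\big(1-\Ot(d^{-0.2})\big).
\]
This proves (a).

By (a) and \eqref{Qmom}, every row has $\E(e^{-y}Q)^k\le(2x_0)^k$ for $k=d^{0.01}$. Hence $\langle e^{-y}Q\rangle\le d^{-0.95}$ except with negligible probability, which proves (c). Inserting (c) into $\E b=\E[A/\zeta]$ completes (b).
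\end{proof}

\begin{lem}\label{contract}
In every system all rows coincide almost surely. For each $y$ there is at most one admissible fixed point.
\end{lem}

\begin{proof}
For the first claim, condition on the marginal $\nu$ of the first two rows, and put $\rho=z^1z^2/\zeta^2$. For the second, take two admissible fixed points and put $\rho=1$. Let $\nu$ be a coupling of the two that is invariant under applying $T$ to both coordinates. Any limit point of averages of the iterates of a coupling will do, since $T$ is continuous.

In both cases $\nu$ is the law of $(T^1,T^2)$ under the weight $\rho$, and both marginals satisfy Lemma~\ref{apriori}(b). We show that $\nu$ lives on the diagonal.

For $1\le\theta\le2$ put $\xi^\theta=(2-\theta)\xi^1+(\theta-1)\xi^2$. The estimates \eqref{Amom} and \eqref{Qmom} apply to its law. Together with Lemma~\ref{apriori}(a) they show that
\begin{equation}\label{L2}
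\|A^\theta-B(x_0)/d\|_2+\|e^{-y}Q^\theta-x_0\|_2=\Ot(d^{-1.02}),
\end{equation}
and that $Q^\theta$ has moments of bounded order at most $e^{O(L^2)}$.

For fixed $\theta$, call a tuple of columns \emph{calm} if $A$ and $e^{-y}Q$ are at most $d^{-0.95}$ at each of $1,\theta,2$. In the case of a system we also require $\langle A\rangle\le d^{-0.95}$. A tuple is calm except with negligible probability. Lemma~\ref{apriori}(c) and \eqref{zb} give $\|\rho-1\|_2=O(d^{-0.9})$.

Let $U=\xi^2-\xi^1$, written in the coordinates $(a,b)$. Call a pair of fields \emph{wild} if $\max\{b^1,b^2\}>d^{-0.9}$. With $W=e^{C_0L^2}$ for a large absolute constant $C_0$, put
\[
X^2=\E|U|^2+W\,\E\big[|U|^2;\text{wild}\big].
\]
Let $J_i^\theta$ be the Jacobian matrix of $T^\theta$ with respect to the $i$th field. Then
\[
T^2-T^1=M\sum_iU_i+R,\qquad M=\begin{pmatrix}0&x_0\\-B(x_0)/d&0\end{pmatrix},\qquad R=\int_1^2\sum_i(J_i^\theta-M)U_i\,d\theta .
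\]
We claim that
\begin{equation}\label{claim}
\begin{aligned}
\E\big[(1+\rho)|R|^2\big]+\E\Big[\rho\,\Big|M\sum U_i\Big|^2;\rho>2\Big]&\\
{}+W\,\E\big[\rho\,|T^2-T^1|^2;(T^1,T^2)\text{ wild}\big]&\le\Ot(d^{-0.04})X^2 .
\end{aligned}
\end{equation}

Use $|\sum V_i|^2\le m\sum|V_i|^2$. Recall also that the expectation of a sum over the columns of a Poisson tuple is $d$ times the expectation of the term belonging to one extra independent column. So each of the three terms is at most $\sup_\theta d\,\E[(m+1)\Gamma|U|^2]$. Here $U$ and $J$ belong to the extra column, and $\Gamma$ is, respectively,
\[
(1+\rho)|J-M|^2,\qquad\rho|M|^2\one\{\rho>2\},\qquad W\rho|J|^2\one\{(T^1,T^2)\text{ wild}\}.
\]
Until the claim is proved, let $A$ and $Q$ refer to the other $m$ columns, which are independent of $U$. By \eqref{zb} we always have $\rho=O(e^{2y}Q^1Q^2)$ and $|J|=O(e^{2y}Q^\theta)$. There are three cases.

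\smallskip\noindent\emph{The other columns are not calm.} By these bounds and Cauchy--Schwarz, the contribution is a negligible multiple of $\E|U|^2$, even with the factor $W$.

\smallskip\noindent\emph{The other columns are calm and the extra column is wild.} An extra column cannot increase $A$, so $(T^1,T^2)$ is not wild and the third $\Gamma$ vanishes. The first two contribute at most $e^{O(L^2)}\E[|U|^2;\text{wild}]$. This is at most $X^2/d$ if $C_0$ is large enough.

\smallskip\noindent\emph{The other columns are calm and the extra column is not wild.} Now $\rho\le2$, so the second and third $\Gamma$ vanish. For the enlarged tuple, $z=1+O(d^{-0.95})$. The two numerators of $T$ and the two partial derivatives of $z$ are all $O(d^{-0.95})$. Differentiating the numerators gives
\[
J=\begin{pmatrix}0&e^{-y}Q^\theta\\-A^\theta&0\end{pmatrix}+O(d^{-1.9}).
\]
By \eqref{L2}, and since $\prob(m>2d)$ is negligible, the contribution is $\Ot(d^{-0.04})\E|U|^2$. This proves \eqref{claim}.

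\smallskip
By the invariance of $\nu$ and \eqref{claim},
\[
X^2\le4\,\E\Big|M\sum U_i\Big|^2+\Ot(d^{-0.04})X^2 .
\]
Moreover $\E|M\sum U_i|^2=d\,\E|MU|^2+d^2|M\,\E U|^2$, and $|M|=\Ot(1/d)$. Hence
\begin{equation}\label{Xb}
X^2\le\Ot(1)\,|\E U|^2+\Ot(d^{-0.04})X^2 .
\end{equation}
To bound the mean, use the invariance again:
\[
\E U=\E[\rho(T^2-T^1)]=dM\,\E U+\E\Big[(\rho-1)M\sum U_i\Big]+\E[\rho R].
\]
By Cauchy--Schwarz, the last two terms are $\Ot(d^{-0.02})X$. The matrix $I-dM$ has determinant $1+dx_0B(x_0)$, and its inverse has norm $O(1)$. So $|\E U|=\Ot(d^{-0.02})X$. Now \eqref{Xb} gives $X^2\le\Ot(d^{-0.04})X^2$, and therefore $X=0$.
\end{proof}

The set of laws on fields is compact, admissibility is a closed condition, and $T$ is continuous in $y$ and the fields. By uniqueness, the set of $y\in[3L,3L^2]$ for which $\pi_y$ exists is therefore closed, and $\pi_y$ is continuous on it. So are $\Phi(y)$ and $\gamma(y)$, by dominated convergence.

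\section{The limit}\label{SEC:lim}

Let $\Sigma$ be a profile and $f$ a penalty. Let $N$ run through a sequence that defines $\Sigma$, choose $n\in W_N$ uniformly, and let $G\sim\G(n,d/n)$. Cutting the range of costs into short intervals shows that
\[
n^{-1}\ln Z\to\max(\Sigma-f)\qquad\text{in probability.}
\]
It also shows that, for $C\sim\mu$, the ratio $H(C)/n$ is a.a.s.\ within $o(1)$ of a maximiser of $\Sigma-f$. If $\Sigma$ is positive at all maximisers, then $\sum_C\mu(C)^2\to0$ in probability.

\begin{prop}\label{key}
Suppose that all maximisers of $\Sigma-f$ lie below $x_0+w$. Suppose also that either there is only one, or $f$ is linear on $[0,x_0+w]$. Let $y$ be the value of $f'$ at the maximisers.
\begin{itemize}
\item[(a)] We have $y>3L$.
\item[(b)] Suppose that $y\le3L^2$ and that $\Sigma$ is positive at all maximisers. Then $\pi_y$ exists and $\E H(C)/n\to\gamma(y)$. For fixed $j$, the joint law under $\mu$ of the types of $j$ random vertices is asymptotically a product of independent fields of law $\pi_y$. If the maximiser $x$ is unique, then $y=Y(x)+O(d^{-0.15})$.
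\end{itemize}
\end{prop}

\begin{proof}
Form $G^+$ by adding a vertex and joining it to each old vertex with probability $d/n$. As $n$ is uniform on $W_N$, the laws of $G$ and $G^+$ differ by $o(1)$ in total variation.

If the new vertex has degree $m$, the weight of each cluster changes by a factor bounded in terms of $m$ and $f$. For clusters of cost near a maximiser, Lemma~\ref{cavity} identifies this factor as $(1+o(1))e^{-y\Delta}$, times a number that does not depend on the cluster. So, up to $o(1)$ in expected total variation,
\begin{equation}\label{tilt}
\mu^+\text{ is $\mu$ reweighted by $e^{-y\Delta}$,}
\end{equation}
where $\Delta$ is computed by \eqref{rule} from the types of the neighbours.

\smallskip
(a) Suppose $y\le3L$. By Lemma~\ref{loose}, a random vertex has type $2$ with probability at most $e^{-L^2/25}+o(1)$. Hence the $\mu$-average of $e^{-y\Delta}$ exceeds $2$ with probability at most $d^{-2}$. By Lemma~\ref{loose} again, all neighbours of the new vertex have type $0$ with probability at least $e^{-dx_1}\ge2/d$.

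By \eqref{tilt}, the new vertex therefore has type $2$ with probability at least $e^{-y}/(2d)\ge d^{-5}$. But it is a random vertex of $G^+$, so this contradicts the first bound.

\smallskip
(b) Let $R\to\infty$ sufficiently slowly. Choose $r\in\{1,\dots,R\}$ uniformly, and choose $r$ independent random vertices, the \emph{pins}. For a cluster $C$ and a vertex $u$, let $\xi_u^C$ be the law of the type of $u$ under $\mu$, conditioned on the pins having the same types as in $C$.

Under this conditioning, the types of $j$ random vertices are independent up to $o(1)$ in expected total variation. This is the pinning argument, which we recall. Let $h_r$ be the conditional entropy of the type of a random vertex given $r$ pins. It is nonincreasing in $r$ and at most $\ln3$. The expected relative entropy between the joint law of the $j$ types and the product of its marginals is $\sum_{i<j}(h_r-h_{r+i})$. Its average over $r$ is $O(j^2/R)$, and Pinsker's inequality applies.

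Draw clusters $C_1,C_2,\dots$ independently from $\mu$. Let $\Lambda_N$ be the law of the column $(\xi_u^{C_1},\xi_u^{C_2},\dots)$ for a uniformly random vertex $u$. Let $\Lambda$ be any subsequential limit of $\Lambda_N$ in distribution. We check that it is a system.

\emph{Admissibility.} The mean of $a$ in a row is a conditional expectation of the proportion of vertices of nonzero type. By Lemma~\ref{loose}, this proportion is a.a.s.\ within $e^{-L^2/25}$ of $H(C)/n$.

The mean of $a^2$ is the expected proportion of vertices that have nonzero type in both of two conditionally independent clusters. There are at most $3^R$ conditions, and $\sum\mu(C)^2\to0$, so these two clusters are a.a.s.\ distinct. Their ground states then share at most $\delta n$ vertices. So in the limit the mean of $a^2$ is at most $\delta+2e^{-L^2/25}\le d^{-1.04}$.

\emph{Invariance.} Use the same pins in $G^+$. By Lemma~\ref{cavity}, the pins and any fixed number of further random vertices a.a.s.\ keep their types. Combining \eqref{tilt} with the conditional independence above gives three facts, each up to an error that tends to $0$ in probability.
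\begin{itemize}
\item The probability of a pattern of types on the pins is multiplied by $z/\zeta$. Here $z$ is computed from the fields of the neighbours under that pattern, and $\zeta$ is its $\mu$-average.
\item Under that pattern, the new vertex has field $T$.
\item Under that pattern, a random old vertex keeps its field.
\end{itemize}
Let $\nu$ be the marginal of $\Lambda_N$ on $k$ rows, and let $F$ and $g$ be continuous. The new vertex is a random vertex of $G^+$, and $G^+$ has asymptotically the law of $G$. Hence
\[
\E\Big[F(\nu)\int g\,d\nu\Big]=\E\Big[F(\nu)\,\frac{z^1\cdots z^k}{\zeta^k}\,g(T^1,\dots,T^k)\Big]+o(1).
\]
We have $e^{-y}\le z\le e^{ym}$, and $\zeta$ is approximated by the average of $z$ over many rows, uniformly in $N$. So we may pass to the limit, and \eqref{inv} follows.

By Lemma~\ref{contract}, all rows of $\Lambda$ coincide. The weight in \eqref{inv} is then $1$, so the common law of the rows is an admissible fixed point, necessarily $\pi_y$. The fields are thus asymptotically independent of the pattern on the pins. This gives the claimed product form under $\mu$ itself. The relation between $y$ and $x$ follows from Lemma~\ref{apriori}(a).

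It remains to compute the cost. By \eqref{tilt} and the product form, the mean of $\partial_v$ for the new vertex of $G^+$ tends to $-\frac{\partial}{\partial y}\E\ln z$. Similarly, a sum over the edges of $G$ has the same expectation as $\binom n2p$ times the term of one extra random edge. By Lemma~\ref{cavity}(b), the mean of $\partial_e$ for that edge tends to $-\frac{\partial}{\partial y}\E\ln z_e$. Both derivatives are taken with the law $\pi_y$ fixed. Lemma~\ref{energy} now gives $\E H(C)/n\to\gamma(y)$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{MAIN} and~\ref{CLUSTERS}]
For a profile $\Sigma$ and $y\ge y_0$ put $\varphi_\Sigma(y)=\sup_x(\Sigma(x)-yx)$. Let $x'=x_0+w/2$, so that $y_0=Y(x')$. By \eqref{dict},
\[
s(x)-yx\le s(x')-yx'-L^2d^{-1.2}/10
\]
for $y\ge y_0$ and $x_0+w\le x\le x_1$, and also for $y=y_0$ and $x=x_0$. By Lemma~\ref{profile}, the supremum defining $\varphi_\Sigma(y)$ is therefore attained, and only below $x_0+w$. Moreover $\varphi_\Sigma(y_0)+y_0x_\Sigma\ge d^{-1.2}$.

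The function $\varphi_\Sigma(y)+yx_\Sigma$ is nonnegative, nonincreasing and $1$-Lipschitz. Where it is positive, $\Sigma$ is positive at all maximisers. Define
\[
y_*=\sup\{y:\ \varphi_\Sigma(y)+yx_\Sigma>0\text{ for every profile }\Sigma\}.
\]
Then $y_*>y_0$.

For $y\ge y_0$, let $f_y$ be a penalty that equals $yx$ for $x\le x_0+w$ and is at least $yx$ beyond. If $y<y_*$ and $y\le3L^2$, then Proposition~\ref{key}(b) applies to $f_y$ and to every profile. By Lemma~\ref{apriori}(a) this forces $y\le Y(x_0)+1/2$. Hence $y_*\le Y(x_0)+1/2$, and $\pi_y$ exists on $[y_0,y_*)$. By the remark after Lemma~\ref{contract}, it exists at $y_*$ as well.

\medskip\noindent{\bf Step 1: the range $y_0\le y<y_*$.}
Let $F_n=\E[\ln Z;\ G\text{ good}]$, for $G\sim\G(n,d/n)$ and the penalty $f_y$. Start from $\G(n,d/(n+1))$. Adding one vertex gives $\G(n+1,d/(n+1))$. Adding instead an asymptotically Poisson number of random edges, with mean $d/2$, gives $\G(n,d/n)$.

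In both cases the change in $\ln Z$ is at most a constant times one plus the number of new edges, apart from an event of probability $e^{-\Omega(n)}$. By Lemma~\ref{cavity} and Proposition~\ref{key}(b), the average of $F_{n+1}-F_n$ over $n\in W_N$ tends to
\[
\E\ln z-\frac d2\,\E\ln z_e=\Phi(y)
\]
along every sequence that defines a profile. By Lemma~\ref{profile} it does so along all $N$. Summing over consecutive windows gives $F_n/n\to\Phi(y)$. Hence $\varphi_\Sigma(y)=\Phi(y)$ for every profile.

By Proposition~\ref{key}(b), $\gamma(y)$ lies between the least and the greatest maximiser of $\Sigma(x)-yx$. So $\gamma$ is nonincreasing on $[y_0,y_*)$, and
\begin{equation}\label{sandwich}
-\Phi(y)/y<x_\Sigma\le\gamma(y).
\end{equation}
In particular $\Sigma^*(y)>0$.

The convex function $\varphi_\Sigma$ has the continuous subgradient $-\gamma$ on $(y_0,y_*)$. It is therefore differentiable there, and $\gamma(y)$ is the only maximiser. Thus $\Sigma(\gamma(y))=\Sigma^*(y)$, and $\Sigma(\gamma(y)+\eta)\le\Sigma^*(y)+y\eta$. This holds for every profile, so together with Lemma~\ref{sep} it proves Theorem~\ref{CLUSTERS}.

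If $\Sigma^*(y_*)=0$, then letting $y\uparrow y_*$ in \eqref{sandwich} gives $x_\Sigma=\gamma(y_*)$ for every profile. This proves Theorem~\ref{MAIN}. It remains to exclude $\Sigma^*(y_*)>0$.

\medskip\noindent{\bf Step 2: every profile is positive to the right of $x_\Sigma$.}
Suppose that $\Sigma(x)=0$ for some $x\in(x_\Sigma,x_0+w)$. Choose a penalty with $f'(x_\Sigma)=1$ and $f(x)\ge f(x_\Sigma)+1$. Then $x_\Sigma$ is the only maximiser of $\Sigma-f$, which contradicts Proposition~\ref{key}(a).

\medskip\noindent{\bf Step 3: $\Sigma^*(y_*)=0$.}
Suppose not, so that $\bar x=-\Phi(y_*)/y_*$ is less than $\gamma(y_*)$. Let $\eps>0$ be small. By the definition of $y_*$ there is a profile with $\varphi_\Sigma(y_*+\eps)=-(y_*+\eps)x_\Sigma$. For this profile,
\begin{equation}\label{slope}
\Sigma(x)\le(y_*+\eps)(x-x_\Sigma)\qquad\text{for all }x.
\end{equation}
Since $\varphi_\Sigma(y_*)=\Phi(y_*)$ and $\varphi_\Sigma$ is $1$-Lipschitz, we also have $|x_\Sigma-\bar x|\le\eps$.

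Put $\eta=\eps^2/(y_*+2\eps)$. By Step~2, $\Sigma(x_\Sigma+\eta/2)>0$. Choose a penalty with $f(x_\Sigma)=0$ such that
\begin{itemize}
\item $f(x_\Sigma+\eta/2)<\Sigma(x_\Sigma+\eta/2)$,
\item $f'\le y_*+2\eps$ up to $x_0+w$, and
\item $f'\ge y_*+2\eps$ from $x_\Sigma+\eta$ on.
\end{itemize}
Then $\max(\Sigma-f)>0$, so $\Sigma$ is positive at every maximiser. For $x\ge x_\Sigma+\eps$, inequality \eqref{slope} gives
\[
\Sigma(x)-f(x)\le\eps^2-\eps(x-x_\Sigma)\le0.
\]
So every maximiser is within $\eps$ of $x_\Sigma$.

These conclusions persist if we add $\lambda(x-x_\Sigma)$ to $f$ for a small enough $\lambda\in(0,\eps)$. The maximum is a convex function of $\lambda$. Choosing $\lambda$ at a point of differentiability makes the maximiser $x_\eps$ unique. Let $y_\eps\le y_*+3\eps$ be the slope of the penalty at $x_\eps$.

By Proposition~\ref{key}, $\pi_{y_\eps}$ exists, $\gamma(y_\eps)=x_\eps$, and $y_\eps=Y(x_\eps)+O(d^{-0.15})$. As $x_\eps\le x_0+d^{-1.4}+\eps$, it follows for small $\eps$ that
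\[
y_\eps\ge Y(x_0)-O(d^{-0.15})>y_0.
\]
Let $\eps\to0$ along a sequence for which $y_\eps$ converges. The limit $y$ lies in $[y_0,y_*]$, and by continuity $\gamma(y)=\bar x<\gamma(y_*)$. This is impossible, since $\gamma$ is nonincreasing on $[y_0,y_*]$.
\end{proof}

\section{Concluding remarks and open problems}\label{SEC:conc}

By Lemma~\ref{profile}, the limit in Theorem~\ref{MAIN} exceeds the first moment value $x_0$ by at most $d^{-1.4}$. By~\cite[Theorem~1.4(b)]{GLS} the difference is positive. So for large $d$ the first moment is a very good approximation, but it is never exact.

Our proof needs $d$ to be very large, and we have not tried to optimise any of the exponents. It would be interesting to know for which $d$ the formula holds. It may fail in an intermediate range, where the clusters could have a further internal structure.

The argument passes to subsequences and gives no rate of convergence. The domination number is concentrated within about $\sqrt n$ of its median~\cite{GLS}. Is the median itself within $O(\sqrt n)$ of $\gamma(y_*)n$?

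Finally, Lemma~\ref{mono} relies on the fact that additional edges can only help a dominating set. This fails for independent dominating sets, and determining their least size in $\G(n,d/n)$ would need a substitute for that lemma.

\end{document}
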